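\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\red}{red}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}

\title{Limit measures of degenerating dynamics on K3 surfaces and polarized varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
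We consider a degenerating one-parameter family of hyperbolic automorphisms of K3 surfaces, or of polarized endomorphisms in any dimension. When the family is defined over a number field, we prove that the measures of maximal entropy converge weakly to a measure on the central fiber of every model defined over $\Qbar$. The masses that the limit gives to subvarieties are read off from the associated non-archimedean measure. The same holds for almost every complex family in any algebraic parameter space defined over $\Qbar$. For these families, this extends the convergence theorem of DeMarco and Faber to all dimensions. It also refines the hybrid convergence theorems of Favre and Irokawa, for which we obtain a rate.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the limit of the measures of maximal entropy in a degenerating family of complex dynamical systems, taken on the degenerate fiber itself. We begin with a short account of the setting and the result. Precise definitions are in Section \ref{sec:setup}.

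Let $\{f_t:X_t\to X_t\}$ be an algebraic family, parametrized by a curve, which may degenerate at $t=0$. We assume that the $f_t$ are either hyperbolic automorphisms of K3 surfaces or polarized endomorphisms, such as endomorphisms of $\bP^k$ of degree at least two. Each $f_t$ has a unique measure of maximal entropy $\eta_t$. The family also defines a dynamical system over $\bC((t))$, with an invariant probability measure $\eta_0$ on a Berkovich space $X^{\an}$. Favre \cite{Favre} for endomorphisms, and Irokawa \cite{Irokawa} for K3 surfaces, proved that $\eta_t$ tends to $\eta_0$ in the hybrid space.

Now fill in the family by a model $\cX$ with central fiber $\cX_0$. For endomorphisms of $\bP^k$ one may simply take $\cX_0=\bP^k$. Do the measures $\eta_t$ converge on $\cX(\bC)$? The hybrid space does not decide this, since it retains only the orders of magnitude of functions. Consider
\[
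f_t[x:y:z]=[x^2+cz^2:t^{-1}(y^2-z^2):z^2]\quad\text{on }\bP^2.
\]
Here $\eta_0$ does not depend on $c\in\bC$. On the other hand, $\eta_t$ tends to the product of $(\delta_1+\delta_{-1})/2$ with the equilibrium measure of $x^2+c$. In general, $\eta_0$ does not say how mass is distributed along a positive-dimensional subvariety of $\cX_0$, nor whether that distribution settles down.

We answer the question for arithmetic families and for almost all complex ones. Below, $\red:X^{\an}\to\cX_0$ is the reduction map. For a vertical ideal $\fa$ on $\cX$, we write $\varphi_{\fa}$ and $\log|\fa|$ for the complex and non-archimedean model functions attached to it.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Suppose that the family and the model $\cX$ are defined over a number field $F\subset\bC$.
\begin{enumerate}
\item As $t\to0$, the measures $\eta_t$ converge weakly on $\cX(\bC)$ to a probability measure $\eta_{\cX}$ on $\cX_0(\bC)$.
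\item For every closed subvariety $V\subset\cX_0$ defined over $F$, we have $\eta_{\cX}(V(\bC))=\eta_0(\red^{-1}V)$.
\item For every vertical ideal $\fa$ defined over $F$,
\[
\int\varphi_{\fa}\,d\eta_t=\Big(\int\log|\fa|\,d\eta_0\Big)\log|t|^{-1}+O\big(\log\log|t|^{-1}\big).
\]
\end{enumerate}
If $F$ is any finitely generated field of characteristic zero, the same holds for almost every embedding $F\to\bC$, with the cube of $\log\log|t|^{-1}$ in \textup{(3)}.
\end{thm}

Since $F$ may be replaced by a finite extension, the theorem covers all models and subvarieties defined over its algebraic closure. We make no claim about the exceptional embeddings, nor about meromorphic families that are not algebraic.

On $\bP^1$, convergence on the central fiber is the theorem of DeMarco and Faber \cite{DF}; see also Okuyama \cite{Ok1,Ok2}. It needs no arithmetic hypothesis. Its proof uses the fact that, apart from the case of good reduction, the limit is a sum of atoms whose weights are determined by $\eta_0$. The example above shows that this mechanism fails already on $\bP^2$. To our knowledge, the general results available in higher dimension concern only the hybrid limit \cite{Favre,Irokawa,PS}, in the spaces developed by Boucksom and Jonsson \cite{BJ}. They give (3) with error $o(\log|t|^{-1})$. For the related problem of canonical heights in families, Ingram \cite{Ingram} saved a power in the error term for points, and Gauthier and Vigny \cite{GV} found the leading term for subvarieties. DeMarco and Okuyama \cite{DO} showed that Liouville-type parameters can make the error term of a degenerating potential unbounded. They also explained why their construction is impossible over $\Qbar$. The product formula is used for a similar purpose by Jonsson and Reschke \cite{JR}.

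The difficulty in (1) is that potential theory controls only averages of $\int\varphi\,d\eta_t$ over discs in the parameter $t$. It leaves open the possibility of jumps on very thin sets of parameters. To exclude them, we approximate $\eta_t$ by the fibers of algebraic curves, obtained by pulling back hyperplanes by the $n$-th iterates. Taking $n$ of order $\log\log|t|^{-1}$ is enough. The orbit segments through these curves have bounded height. By the product formula, only a proportion $O(n/\log|t|^{-1})$ of the sheets can then be ramified near a given small $t$, and the other sheets move slowly by Schottky's theorem. Counting unramified sheets is an idea of Lyubich \cite{Ly} and Briend--Duval \cite{BD}. It underlies the laminarity theorems of \cite{BLS,Cantat}, and is used in families in \cite{BBD}. The new point is an arithmetic bound on the ramification near the puncture.

\subsection*{Organization of this paper}
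Section \ref{sec:setup} describes the dynamical systems, their models, and the hybrid limit. Section \ref{sec:background} recalls the facts on heights and potentials that we need. The proofs occupy the last two sections. Section \ref{sec:criterion} involves no dynamics: it gives a criterion for the convergence of measures approximated by algebraic curves, and an arithmetic inequality for checking it. In Section \ref{sec:main} we apply these to the invariant measures.

\section{General setup and the dynamics over complex and non-archimedean varieties}\label{sec:setup}

This section fixes the objects that appear in Theorem \ref{thm:main}. We normalize $dd^c$ by $dd^c\log|t|=\delta_0$. On a projective space, $\omega=dd^c\log\|z\|$ is the Fubini--Study form, where $\|\cdot\|$ is the euclidean norm.

\subsection{K3 surfaces and polarized varieties}\label{ss:dyn}
Let $F$ be a finitely generated field of characteristic zero. Let $B^+$ be a smooth, geometrically connected affine curve over $F$. Let $t\in\cO(B^+)$ have exactly one zero, which is simple and $F$-rational; we denote it by $0$. Put $B=B^+\setminus\{0\}$. We may remove finitely many points from $B$ whenever convenient.

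Let $\pi:X\to B$ be smooth and projective, with geometrically connected fibers of dimension $k\geq1$. Let $f:X\to X$ be a morphism over $B$ of one of the following types.
\begin{itemize}
\item[(K)] The fibers are K3 surfaces and $f$ is an automorphism. The spectral radius $\lambda$ of $f^*$ on the Picard group of the generic fiber is greater than $1$.
\item[(P)] There are a relatively ample line bundle $M$ and an integer $\lambda\geq2$ with $f^*M\simeq M^{\otimes\lambda}$.
\end{itemize}
In case (K), the real Picard group of the generic fiber contains nef classes $\theta_\pm$ with $f^*\theta_\pm=\lambda^{\pm1}\theta_\pm$ and $\theta_+\cdot\theta_->0$. In particular, $\theta_++\theta_-$ is big. The intersection form is negative definite on the orthogonal complement of $\theta_\pm$, so the powers of $f^*$ are bounded there \cite{Cantat}.

Fix an embedding $F\to\bC$. Choose $0<\rho<1$ so that $t$ identifies a neighborhood of $0$ in $B^+(\bC)$ with a disc of radius greater than $\rho$. Put
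\[
\bD^*=\{0<|t|<\rho\},\qquad L=L(t)=\log|t|^{-1}.
\]
In case (K), each $X_t$ carries Green currents $T_\pm$ with continuous potentials in the classes $\theta_\pm$. The measure $\eta_t$ is $T_+\wedge T_-$, normalized to have mass one \cite{Cantat}. In case (P), it is the normalization of $T^k$, where $T$ is the Green current in the class of $M$ \cite{BD,DS}.

\subsection{Models and the hybrid limit}\label{ss:models}
A \emph{model} is an integral closed subscheme $\cX\subset\bP^N\times B^+$, flat over $B^+$, whose restriction to $B$ is identified with $X$. Write $x=(x_0,\ldots,x_N)$ for the homogeneous coordinates, and also for the projection $X\to\bP^N$. After a linear change of coordinates, the equation
\[
\prod_i x_i\prod_{i<j}(x_i-x_j)=0
\]
defines a divisor $E$ on $X$.

A \emph{vertical ideal} is a coherent ideal $\fa$ on $\cX$ that contains $t^b$ for some $b\geq1$. For large $m$, the sheaf $\fa(m)$ is generated by homogeneous polynomials $s=(s_0,\ldots,s_r)$ of degree $m$ in $x$, with coefficients in $\cO(B^+)$. We set
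\[
\varphi_{\fa}=\log\big(\|s\|/\|x\|^m\big).
\]
Over $\bD^*$ we have $-bL-C\leq\varphi_{\fa}\leq C$. Another choice of $m$ and $s$ changes $\varphi_{\fa}$ by a bounded function.

Let $X^{\an}$ be the Berkovich analytification of $X$ over $\bC((t))$, with $|t|=e^{-1}$. Using the maximum norm, the same formula defines a continuous function $\log|\fa|\leq0$ on $X^{\an}$. It is negative exactly on $\red^{-1}V$, where $V$ is the zero set of $\fa$. Let $\eta_0$ be the normalized Monge--Amp\`ere measure of the non-archimedean Green metrics \cite{Favre,Filip}. We use hybrid convergence in the following form.

\begin{prop}[\cite{Favre,Irokawa}]\label{prop:hybrid}
For every vertical ideal $\fa$,
\[
\lim_{t\to0}\frac1{L(t)}\int\varphi_{\fa}\,d\eta_t=\int\log|\fa|\,d\eta_0.
\]
\end{prop}

Case (K) is \cite[Theorem 1.1]{Irokawa}. Case (P) follows from \cite[Theorem 4.2]{Favre}, since the Green potential is a limit of model functions with error $O(\lambda^{-n}L)$; see also \cite{PS}.

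\subsection{Fields of definition}\label{ss:fields}
Let $S$ be an integral variety over $\bQ$ with function field $F$. The embeddings $F\to\bC$ are the points of $S(\bC)$ that lie in no proper closed subset defined over $\bQ$. They form a set of full Lebesgue measure, and ``almost every embedding'' refers to this measure. If $F$ is a number field, then $S(\bC)$ is finite, and ``almost every'' means ``every''. We put $\kappa=1$ in that case and $\kappa=3$ otherwise.

\section{Heights and Monge--Amp\`ere measures}\label{sec:background}

Here we recall three standard tools. None of them depends on the dynamics.

\subsection{Heights in families}\label{ss:heights}
Let $h$ be the absolute logarithmic height on projective space. The height of a number, vector, or matrix is the height of the point whose homogeneous coordinates are $1$ and its entries. We use the following facts about quasi-projective varieties over $\Qbar$; see \cite{BG,CS,Sil11}.
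\begin{itemize}
\item[(H1)] If $\iota:Y\to\bP^{r}$ is a quasi-finite morphism and $g:Y\to\bP^{r'}$ is any morphism, then $h\circ g\leq C(1+h\circ\iota)$.
\item[(H2)] Let $Y\to W$ be projective, and let $h_W\geq1$ be a height coming from a projective embedding of $W$. After shrinking $W$, a class $\theta\in\Pic(Y)\otimes\bR$ has a height $h_\theta$, well defined up to $O(h_W)$. It is linear in $\theta$ and compatible with morphisms over $W$. We have $h_\theta\geq-O(h_W)$ everywhere if $\theta$ is relatively ample, and outside the support if $\theta$ is an effective divisor.
\end{itemize}

\subsection{Random hyperplanes}\label{ss:crofton}
Let $da$ be the Haar probability measure on a compact torus $(S^1)^{J+1}$. The function $z\mapsto\int\log|a\cdot z|\,da$ is continuous on $\bC^{J+1}\setminus\{0\}$ and differs from $\log\|z\|$ by a bounded function. It defines a positive closed current $\omega'$ on $\bP^J$ with continuous potentials, namely the average of the hyperplanes $H_a=\{a\cdot z=0\}$.

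Let $g_1,\ldots,g_k$ be morphisms from a projective $k$-fold to $\bP^J$. Averaging successively over independent $a_1,\ldots,a_k$ gives Crofton's formula
\begin{equation}\label{eq:crofton}
\bE\,[g_1^*H_{a_1}\cap\cdots\cap g_k^*H_{a_k}]=g_1^*\omega'\wedge\cdots\wedge g_k^*\omega'.
\end{equation}
The intersection is proper almost surely, because proper algebraic subsets of the torus have measure zero.

\subsection{Schottky's theorem}\label{ss:schottky}
We use it in the following form. There is an absolute constant $C$ such that any holomorphic function $\xi:D(z,r)\to\bC\setminus\{0,1\}$ with $|\xi(z)|\leq1$ satisfies $|\xi'(z)|\leq C/r$.

\section{Weak convergence of measures approximated by multisections}\label{sec:criterion}

No dynamical system appears in this section. We keep the model $\cX$ and an embedding $F\to\bC$. We let $\{\eta_t\}_{t\in\bD^*}$ be any probability measures on the fibers $X_t$ that satisfy the conclusion of Proposition \ref{prop:hybrid} for some probability measure $\eta_0$.

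\subsection{The criterion}
A \emph{test function} is a function $\varphi$ on $X(\bC)$ of one of two kinds. Each comes with a positive form $\Omega$ such that $-\Omega\leq dd^c\varphi\leq\Omega$.
\begin{itemize}
\item The pull-back by $x$ of a smooth function on $\bP^N$. Here $\Omega$ is a multiple of $x^*\omega$.
\item A function $\varphi_{\fa}$. Here $\Omega=\Omega_{\fa}:=s^*\omega+m\,x^*\omega$.
\end{itemize}
Given $\fa$ with generators $s$ and an integer $q\geq1$, let $\fa_q$ be the vertical ideal such that $\fa_q(mq)$ is generated by the $s_i^q$ and the $t\,x_j^{mq}$. With these generators,
\begin{equation}\label{eq:aq}
q^{-1}\varphi_{\fa_q}=\max(\varphi_{\fa},-L/q)+O(1),\qquad \log|\fa_q|=\max(q\log|\fa|,-1),
\end{equation}
where $O(1)$ is uniform in $q$.

Suppose that for each large $n$ we are given smooth closed curves $\Gamma_{n,a}\subset X$, depending measurably on a random parameter $a$. We assume that $\Gamma_{n,a}$ is finite of degree $D_n$ over $B$ and has no component in $E$. Let $\eta_{n,t}$ be the expectation of the counting measure on its fiber over $t$, with multiplicities, divided by $D_n$. Let $R_{n,a}$ be the sum of the ramification divisor of $\Gamma_{n,a}\to B$ and the divisor $E|_{\Gamma_{n,a}}$.

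For a positive measure or an effective divisor $\nu$ on a curve equipped with the function $t$, put
\[
N(\nu)=\int_{0<|t|<1}\log|t|^{-1}\,d\nu.
\]
For a positive $(1,1)$-form $\Omega$ on $X$, put $I(\Omega)=\liminf_n D_n^{-1}\,\bE\,N(\Omega|_{\Gamma_{n,a}})$.

\begin{prop}\label{prop:criterion}
Assume the following conditions.
\begin{itemize}
\item[(A)] There is $0<\vartheta<1$ such that, for every test function $\varphi$ and $t\in\bD^*$,
\[
\Big|\int\varphi\,d\eta_{n,t}-\int\varphi\,d\eta_t\Big|\leq C_\varphi\,\vartheta^nL(t).
\]
\item[(B)] $\bE\,N(R_{n,a})\leq Cn^\kappa D_n$.
\item[(C)] $I(x^*\omega)<\infty$. For every vertical ideal $\fa$ over $F$, with a fixed choice of generators, $I(\Omega_{\fa})<\infty$ and $\liminf_q q^{-1}I(\Omega_{\fa_q})<\infty$.
\end{itemize}
Then $\eta_t$ converges weakly to a probability measure $\eta_{\cX}$ on $\cX_0(\bC)$. For every vertical ideal $\fa$ over $F$, with zero set $V$, we have $\eta_{\cX}(V(\bC))=\eta_0(\red^{-1}V)$ and
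\begin{equation}\label{eq:rate}
\int\varphi_{\fa}\,d\eta_t=L\int\log|\fa|\,d\eta_0+O\big((\log L)^\kappa\big).
\end{equation}
\end{prop}

For a test function $\varphi$, write $u(t)=\int\varphi\,d\eta_t$ and $u_n(t)=\int\varphi\,d\eta_{n,t}$. For $0<\delta\leq1/2$, let $u^\delta(t)$ be the mean of $u$ over the disc $D(t,\delta|t|)$. The first lemma below controls $u^\delta$, and the second compares $u$ with $u^\delta$.

\begin{lmm}\label{lmm:mean}
Let $u$ be a measurable function on $\bD^*$ with $|u|\leq AL$. Suppose that $dd^cu$ is a signed measure with $N(|dd^cu|)\leq A$. Then there is $\gamma\in\bR$ such that
\[
|u^\delta(t)-\gamma L(t)|\leq CA\Big(1+\frac{\log\delta^{-1}}{L(t)}\Big)\qquad(0<|t|\leq\rho/2),
\]
where $C$ depends only on $\rho$. For fixed $\delta$, the function $u^\delta-\gamma L$ has a limit as $t\to0$, and this limit does not depend on $\delta$.
\end{lmm}

\begin{proof}
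The measure $\nu=dd^cu$ has finite mass on $\bD^*$, since $L\geq\log\rho^{-1}>0$. Put $U(t)=\int\log|t-z|\,d\nu(z)$. Let $K_\delta(t,z)$ be the mean of $\log|\cdot-z|$ over $D(t,\delta|t|)$.

If $|z|\geq2|t|$, then $K_\delta(t,z)=\log|t-z|=\log|z|+O(1)$. If $|z|<2|t|$, then $|K_\delta(t,z)|\leq L(t)+\log\delta^{-1}+2$ and $L(t)\leq CL(z)$. In both cases,
\[
|K_\delta(t,z)|\leq CL(z)\big(1+\log\delta^{-1}/L(t)\big).
\]
Hence $|U^\delta|\leq CA(1+\log\delta^{-1}/L)$. By dominated convergence, $U^\delta(t)\to\int\log|z|\,d\nu(z)$ as $t\to0$.

The function $u-U$ agrees almost everywhere with a harmonic function $w$ on $\bD^*$. For $|t|\leq3\rho/4$ we have $w=u^{1/4}-U^{1/4}$, so $|w|\leq CAL$ there. Therefore $w=\gamma L+w_0$, where $|\gamma|\leq CA$ and $w_0$ is harmonic across $0$. By the maximum principle, $|w_0|\leq CA$ on $|t|\leq3\rho/4$. Both assertions follow from $u^\delta=\gamma L+w_0+U^\delta$.
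\end{proof}

\begin{lmm}\label{lmm:osc}
Assume \textup{(A)} and \textup{(B)}. Let $t$ be small and $|t'-t|\leq\delta|t|$.
\begin{enumerate}
\item If $\varphi$ comes from a smooth function on $\bP^N$ and $\delta\leq1/4$, then $|u(t)-u(t')|\leq C\big(\delta+(\log L)^\kappa/L\big)$.
\item If $\varphi=\varphi_{\fa}$, $t^b\in\fa$, and $\delta=|t|^b$, then $|u(t)-u(t')|\leq C(\log L)^\kappa$.
\end{enumerate}
Here $L=L(t)$, and $C$ depends only on $\varphi$ and the family.
\end{lmm}

\begin{proof}
Put $\Delta=D(t,|t|/2)$ and $n=\lceil2\log L/\log\vartheta^{-1}\rceil$. By (A), $|u-u_n|\leq C/L$ on $\Delta$. So it suffices to estimate $u_n(t)-u_n(t')$.

Consider the connected components of $\Gamma_{n,a}\cap\pi^{-1}\Delta$. Call a component \emph{good} if it is the graph of a section $y:\Delta\to X\setminus E$. By the Riemann--Hurwitz formula, a component of degree $d\geq2$ carries at least $d-1\geq d/2$ ramification points, counted with multiplicity. Thus the components that are not good have total degree at most twice the degree of $R_{n,a}$ over $\Delta$. The weight $\log|t|^{-1}$ is at least $L/2$ on $\Delta$. By (B), the expected proportion of sheets lying in such components is therefore at most $Cn^\kappa/L$. These sheets contribute $O(n^\kappa/L)$ to $u_n(t)-u_n(t')$ in case (1). They contribute $O(n^\kappa)$ in case (2), where $|\varphi|\leq CL$.

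On a good component, every ratio $x_i/x_j$ with $i\neq j$ is a holomorphic function omitting $0$ and $1$. At each point of $D(t,|t|/4)$, choose $j$ with $|x_j|$ maximal and apply Schottky's theorem. This bounds the derivative of $x\circ y$ by $C/|t|$ for the Fubini--Study metric. Hence $x(y(t))$ and $x(y(t'))$ are at distance at most $C\delta$, which proves (1).

For (2), note that $\|s\|/\|x\|^m$ is Lipschitz on $\bP^N\times\{|t|\leq\rho\}$. On $\pi^{-1}\Delta$ it is bounded below by $C^{-1}|t|^b$. So $|\varphi_{\fa}(y(t))-\varphi_{\fa}(y(t'))|\leq C|t|^{-b}\delta=C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Push-forward by a finite map commutes with $dd^c$. Hence
\[
|dd^cu_n|\leq D_n^{-1}\,\bE\,\pi_*(\Omega|_{\Gamma_{n,a}})\quad\text{on }\bD^*.
\]
By (A), $u_n\to u$ locally uniformly. Testing against smooth compactly supported functions bounded in absolute value by $L$, we obtain
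\begin{equation}\label{eq:jensen}
N(|dd^cu|)\leq I(\Omega).
\end{equation}
By (C), Lemma \ref{lmm:mean} therefore applies to the test functions considered below.

Let $\varphi$ be smooth on $\bP^N$. Then $u$ is bounded, so $\gamma=0$, and $u^\delta$ tends to a limit $\ell$ independent of $\delta$. Lemma \ref{lmm:osc}(1) gives $\limsup_{t\to0}|u(t)-\ell|\leq C\delta$ for every small $\delta$. Hence $u(t)\to\ell$. It follows that $x_*\eta_t$ converges weakly on $\bP^N$. Equivalently, $\eta_t$ converges to a probability measure $\eta_{\cX}$ on $\cX_0(\bC)$.

Let $\varphi=\varphi_{\fa}$. Proposition \ref{prop:hybrid} identifies $\gamma$ with $\int\log|\fa|\,d\eta_0$. Take $\delta=|t|^b$, so that $\log\delta^{-1}/L=b$. Lemmas \ref{lmm:mean} and \ref{lmm:osc}(2) then give \eqref{eq:rate}.

It remains to compute $\eta_{\cX}(V)$. Put $v_q(t)=q^{-1}\int\varphi_{\fa_q}\,d\eta_t$. By \eqref{eq:aq}, \eqref{eq:jensen}, and (C), infinitely many $v_q$ satisfy the hypotheses of Lemma \ref{lmm:mean} with one and the same $A$. For these $q$, Proposition \ref{prop:hybrid} identifies the slope, and we get
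\begin{equation}\label{eq:uniform}
\Big|v_q^{1/2}(t)-\frac{L(t)}q\int\max(q\log|\fa|,-1)\,d\eta_0\Big|\leq C
\end{equation}
with $C$ independent of $q$ and $t$. Here $v_q^{1/2}$ denotes the mean with $\delta=1/2$.

Fix $c\geq1$, take $t=e^{-qc}$, and let $q\to\infty$. The second term in \eqref{eq:uniform} tends to $-c\,\eta_0(\red^{-1}V)$. Over $D(t,|t|/2)$ we have $q^{-1}\varphi_{\fa_q}=\max(\varphi_{\fa},-c)+O(1)$, and $\max(\varphi_{\fa},-c)$ is continuous on the model. The convergence already proved gives
\[
\Big|\int\max(\varphi_{\fa},-c)\,d\eta_{\cX}+c\,\eta_0(\red^{-1}V)\Big|\leq C',
\]
with $C'$ independent of $c$. Divide by $c$ and let $c\to\infty$. The functions $c^{-1}\max(\varphi_{\fa},-c)$ converge boundedly to minus the indicator function of $V(\bC)$, and the equality follows.
\end{proof}

\subsection{An arithmetic bound}
Conditions (B) and (C) will come from the following form of Liouville's inequality.

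\begin{lmm}\label{lmm:liouville}
Let $\Gamma$ be a smooth projective curve over $\bQ$, not necessarily connected. Let $t:\Gamma\to\bP^1$ be finite of degree $d$, and let $p:\Gamma\to\bP^r$ be a morphism, both defined over $\bQ$. Suppose that $h(p(y))\leq H$ for all but finitely many $y$ such that $t(y)$ is a root of unity. Then
\[
N(p^*\omega)\leq d(H+c_r),
\]
where $c_r$ depends only on $r$. If $p=[1:g]$ for a rational function $g$, the same bound holds for the polar divisor of $g$ in place of $p^*\omega$.
\end{lmm}

\begin{proof}
Represent $p$ by rational functions $p_i$. Take the norm of the linear form $\sum w_ip_i$ down to $\bQ(t)$, and scale it so that its coefficients lie in $\bZ[t]$ and have no common factor there. This gives a form $\Phi(t;w)$ of degree $d$ in $w$. By Gauss's lemma, for each $t_0\in\bC$ the form $\Phi(t_0;w)$ is a nonzero multiple of $\prod_{t(y)=t_0}(w\cdot p(y))$, with multiplicities. Write $|\Phi(t)|$ for the largest modulus of its coefficients.

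The ideal of $\bZ[t]$ generated by these coefficients contains a nonzero integer. Modulo each prime factor of that integer, the coefficients have only finitely many common zeros. Hence, for a large prime $q$ and a primitive $q$-th root of unity $\zeta$, the coefficients of $\Phi(\zeta;w)$ generate the unit ideal of $\bZ[\zeta]$. Their projective height is then the mean of $\log|\Phi|$ over the conjugates of $\zeta$. By the factorization into linear forms, this height is at most $d(H+\log(r+1))$. Letting $q\to\infty$ gives
\begin{equation}\label{eq:circle}
\frac1{2\pi}\int_0^{2\pi}\log|\Phi(e^{i\alpha})|\,d\alpha\leq d(H+\log(r+1)).
\end{equation}

Let $W(t)$ be the mean of $\log|\Phi(t;w)|$ over the unit sphere in $w$. Then $dd^cW=t_*p^*\omega$. By Gelfond's inequality \cite[\S1.6]{BG}, $W-\log|\Phi|=O_r(d)$. Also $|\Phi(0)|\geq1$, since $\Phi(0;w)$ is nonzero with integer coefficients. Jensen's formula for $W$ and \eqref{eq:circle} give the first bound.

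If $p=[1:g]$, the coefficient of $w_0^d$ in $\Phi$ is a nonzero polynomial in $\bZ[t]$. Its divisor of zeros is the push-forward of the polar divisor of $g$ to the affine line. Its lowest nonzero coefficient has modulus at least $1$. Jensen's formula and \eqref{eq:circle} give the second bound.
\end{proof}

\section{Degenerating dynamics on the central fiber}\label{sec:main}

\subsection{Construction of the multisections}
We return to the notation of Section \ref{sec:setup}. Choose relatively very ample line bundles $M_1,\ldots,M_{j_0}$ as follows. In case (P), take a single power of $M$. In case (K), take a common multiple of a basis of the Picard group of the generic fiber consisting of ample classes. After shrinking $B$, the pull-back $f^*$ acts on the group they generate by an integer matrix $\mathsf A$.

Let $e:X\to\bP^J$ be the morphism defined by $M_1$. Put $\epsilon_1=\cdots=\epsilon_k=1$ in case (P), and $(\epsilon_1,\epsilon_2)=(1,-1)$ in case (K). For $a=(a_1,\ldots,a_k)\in\bA^{k(J+1)}$, define
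\[
\Gamma_{n,a}=\bigcap_{i=1}^k(e\circ f^{\epsilon_in})^{-1}H_{a_i}.
\]
The incidence variety $\{(y,a):y\in\Gamma_{n,a}\}$ is a vector bundle over $X$, so it is smooth and irreducible. Consequently, for general $a$, the scheme $\Gamma_{n,a}$ is a smooth curve with no component in any prescribed proper closed subset of $X$. It is finite over $B$, of degree
\[
D_n=(f^{\epsilon_1n})^*M_1\cdots(f^{\epsilon_kn})^*M_1>0,
\]
the intersection number being computed on a fiber. We choose $a$ at random in the torus $\bT=(S^1)^{k(J+1)}$.

\begin{prop}\label{prop:approx}
For every embedding $F\to\bC$, these curves satisfy condition \textup{(A)}.
\end{prop}

\begin{proof}
Let $\omega_j$ be the Fubini--Study form on $X$ attached to $M_j$, and put $\omega_v=\sum v_j\omega_j$ for $v\in\bR^{j_0}$. Then
\[
f^*\omega_v=\omega_{\mathsf Av}+dd^c\psi_v,\qquad|\psi_v|\leq C\|v\|L\ \text{ over }\bD^*,
\]
with $\psi_v$ smooth and linear in $v$. Indeed, these functions compare metrics defined by two generating families of sections of the same line bundle. By the Nullstellensatz, the ratio of two such metrics is bounded by a power of $|t|^{-1}$.

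Write the class of $M_1$ as $v_++v'$, where $\mathsf Av_+=\lambda v_+$ and the vectors $\mathsf A^jv'$, $j\geq0$, are bounded. In case (P), $v'=0$. Put $G=\sum_{j\geq0}\lambda^{-j-1}\psi_{v_+}\circ f^j$ and $T_1=\omega_{v_+}+dd^cG$. Then $|G|\leq CL$, and on each fiber
\begin{align*}
(f^n)^*\omega_{v_+}&=\lambda^nT_1-dd^c(G\circ f^n),\\
(f^n)^*\omega_{v'}&=\omega_{\mathsf A^nv'}+dd^c\sum_{j<n}\psi_{\mathsf A^jv'}\circ f^{n-1-j}.
\end{align*}
So $T_1$ is the Green current, up to a positive factor. In case (K), the same computation applies to $f^{-1}$. Recall that $e^*\omega'-\omega_1$ has a bounded continuous potential. For each $i$ we thus obtain
\[
S_{n,i}:=\lambda^{-n}(e\circ f^{\epsilon_in})^*\omega'=T_i+\lambda^{-n}(\alpha_{n,i}+dd^c\chi_{n,i}).
\]
Here $T_i$ is a Green current, $\alpha_{n,i}$ is a combination of the $\omega_j$ with bounded coefficients, and $\chi_{n,i}$ is continuous with $|\chi_{n,i}|\leq CnL$.

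By \eqref{eq:crofton}, $\eta_{n,t}$ is the normalization of $\bigwedge_iS_{n,i}$, while $\eta_t$ is the normalization of $\bigwedge_iT_i$. The difference of the two wedge products is a sum of $k$ terms $(S_{n,i}-T_i)\wedge Q$, with $Q$ positive, closed, and of bounded cohomology class. For a test function $\varphi$, integration by parts on $X_t$ gives
\[
\Big|\int\varphi\,(S_{n,i}-T_i)\wedge Q\Big|\leq\lambda^{-n}\Big(C\sup_{X_t}|\varphi|+CnL\int\Omega\wedge Q\Big)\leq C_\varphi\,n\lambda^{-n}L.
\]
The total masses of the two wedge products differ by $O(\lambda^{-n})$, and that of $\bigwedge_iT_i$ is a positive constant. Hence (A) holds for any $\vartheta\in(\lambda^{-1},1)$.
\end{proof}

We can now state the main theorem in full.

\begin{thm}\label{thm:main}
Let $(X,f)$ be of type \textup{(K)} or \textup{(P)} over a finitely generated field $F$, and let $\cX$ be a model over $F$. For almost every embedding $F\to\bC$, the measures $\eta_t$ converge weakly as $t\to0$ to a probability measure $\eta_{\cX}$ on $\cX_0(\bC)$. Moreover, $\eta_{\cX}(V(\bC))=\eta_0(\red^{-1}V)$ for every closed $V\subset\cX_0$ defined over $F$, and \eqref{eq:rate} holds for every vertical ideal defined over $F$.
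\end{thm}

By Propositions \ref{prop:criterion} and \ref{prop:approx}, it remains to check (B) and (C). In Section \ref{ss:estimate} we bound the heights of the points of $\Gamma_{n,a}$ and of its tangent directions. In Section \ref{ss:proof} we insert these bounds into Lemma \ref{lmm:liouville} and average over the parameters.

\subsection{Estimation of heights along the multisections}\label{ss:estimate}
Spread out $X$, $B$, $t$, $f$, and the projective embeddings over the variety $S$ of Section \ref{ss:fields}, shrinking $S$ as needed. We keep the same letters for the total spaces, and write $\Gamma_{n,a}^\sigma$ for the curve over $\sigma\in S$. For an algebraic point $y$ of $X$ over $\sigma$, put
\[
\tau(y)=1+h(t(y))+h(\sigma).
\]
The map $(t,\sigma)$ is quasi-finite on $B$. By (H1), any height on $B$ is $O(\tau)$. Note also that $\tau\circ f=\tau$.

\begin{prop}\label{prop:heights}
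There are constants $C$ and $n_0$, and for each $n\geq n_0$ a dense open set $\cU_n\subset S\times\bA^{k(J+1)}$ defined over $\bQ$, with the following property. Let $(\sigma,a)\in\cU_n(\Qbar)$, where the coordinates of $a$ are roots of unity. Then all but finitely many $y\in\Gamma^\sigma_{n,a}(\Qbar)$ satisfy
\[
h(x(y))\leq C\tau(y),\qquad h\Big(\frac{d(x_i/x_j)}{dt}(y)\Big)\leq Cn\,\tau(y)\quad(i\neq j),
\]
where the derivative is taken along the curve. The constant $C$ does not depend on $n$, $\sigma$, or $a$.
\end{prop}

\begin{proof}
We first bound the whole orbit segment:
\begin{equation}\label{eq:segment}
h(x(f^jy))\leq C\tau(y)\quad\text{for }0\leq j\leq n\text{ in case (P), and for }|j|\leq n\text{ in case (K)}.
\end{equation}
We apply (H2) to $X\to B$ and to families of linear sections over $B\times\bA^{k(J+1)}$. Since $h(a)=0$, all error terms are $O(\tau)$. Each application requires removing a proper closed subset of the base, which does not depend on $n$. For general $(\sigma,a)$, this removes only finitely many points of the curve.

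\emph{Case \textup{(P)}.} The point $f^ny$ lies in $e^{-1}(H_{a_1}\cap\cdots\cap H_{a_k})$. This family is finite over a dense open subset of the base, so every class on it is relatively ample. Hence $h_M(f^ny)=O(\tau)$. The relation $h_M\circ f=\lambda h_M+O(\tau)$ gives $h_M(f^jy)=O(\tau)$ for $0\leq j\leq n$, by summing a geometric series. Since $M$ is relatively ample, \eqref{eq:segment} follows.

\emph{Case \textup{(K)}.} Tate's limit gives canonical heights \cite{Sil91,CS} with
\[
\hat h_\pm=h_{\theta_\pm}+O(\tau),\qquad\hat h_\pm\circ f=\lambda^{\pm1}\hat h_\pm.
\]
A general hyperplane section $e^{-1}H_{a_i}$ of a fiber is an irreducible curve on which both $\theta_+$ and $\theta_-$ have positive degree. For large $c$, the classes $c\theta_-\pm\theta_+$ and $c\theta_+\pm\theta_-$ are therefore relatively ample on the family of these curves. By (H2), on such a curve
\[
|\hat h_+|\leq c|\hat h_-|+C\tau,\qquad|\hat h_-|\leq c|\hat h_+|+C\tau.
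\]
Apply the first inequality at $f^ny\in e^{-1}H_{a_1}$ and the second at $f^{-n}y\in e^{-1}H_{a_2}$. With $\alpha=|\hat h_+(y)|$ and $\beta=|\hat h_-(y)|$, we get
\[
\lambda^n\alpha\leq c\lambda^{-n}\beta+C\tau,\qquad\lambda^n\beta\leq c\lambda^{-n}\alpha+C\tau.
\]
If $\lambda^{2n}\geq2c$, adding these gives $\alpha+\beta\leq4C\lambda^{-n}\tau$. Hence $\hat h_\pm(f^jy)=O(\tau)$ for $|j|\leq n$.

The class $\theta_++\theta_-$ is big, so it is the sum of a relatively ample class and an effective real divisor $Z$. Outside the support of $Z$, we have $h\circ x\leq C(|\hat h_+|+|\hat h_-|+\tau)$. For general $(\sigma,a)$, no component of $\Gamma^\sigma_{n,a}$ lies in $\bigcup_{|j|\leq n}f^{-j}Z$. This proves \eqref{eq:segment}, and in particular the first assertion.

We turn to the derivatives. Cover $X$ by finitely many open sets on which $M_1$ and the tangent bundle $T_{X/S}$ are trivial. In these frames, $Df$ is given by finitely many matrices of regular functions on open sets, and so is $Df^{-1}$ in case (K). By (H1) and \eqref{eq:segment}, their values along the orbit segment have height $O(\tau)$. The height of a product of two matrices is at most the sum of their heights plus $\log(k+1)$. So $Df^{\epsilon_in}(y)$ has height $O(n\tau)$.

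The tangent line to $\Gamma_{n,a}^\sigma$ at $y$ is the common kernel of the $k$ independent linear forms
\[
d(a_i\cdot e)(f^{\epsilon_in}y)\circ Df^{\epsilon_in}(y).
\]
These also have height $O(n\tau)$. By Cramer's rule, the line is spanned by a vector $v$ of height $O(n\tau)$. Away from finitely many points of the curve, the derivative in the statement equals $d(x_i/x_j)(v)/dt(v)$. It has height $O(n\tau)$ by (H1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}
Shrink $\cU_n$ so that the curves $\Gamma^\sigma_{n,a}$ form a smooth family, are finite over the base curve, and have no component in $E$. Shrink $S$ so that it is finite \'etale over an open subset of $\bA^l$, where $l$ is the transcendence degree of $F$.

\emph{Step 1: averaging.} Fix an integer $\Lambda\geq1$. For a prime $q$, let $\mu_q$ be the group of $q$-th roots of unity. Let $\Sigma_q$ be the set of tuples $(\zeta,\zeta',\sigma,a)$ such that
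\[
\zeta,\zeta'\in\mu_q^l,\qquad\sigma\text{ lies over }\Lambda(\zeta+\zeta'),\qquad a\in\mu_q^{k(J+1)},\qquad(\sigma,a)\in\cU_n.
\]
This finite set is Galois stable, and $h(\sigma)\leq C_\Lambda$ on it.

The sum of two independent uniform points of the unit circle has a positive density on the disc of radius $2$. Divide the counting measure on $\Sigma_q$ by $q^{2l+k(J+1)}$. As $q\to\infty$, its image in $\cU_n(\bC)$ converges weakly to $\mathfrak m_\Lambda\otimes da$. Here $\mathfrak m_\Lambda$ is a finite measure on $S(\bC)$, with positive density over the open polydisc of radius $2\Lambda$. If $l=0$, it is the counting measure on $S(\bC)$.

Let $\Gamma$ be the disjoint union, over $\Sigma_q$, of the smooth compactifications of the curves $\Gamma^\sigma_{n,a}$. It is defined over $\bQ$, and $t$ has degree $O(D_n\#\Sigma_q)$ on it. At points where $t$ is a root of unity, $\tau\leq1+C_\Lambda$. We shall apply Lemma \ref{lmm:liouville} to $\Gamma$.

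The quantities $N(R_{n,a}^\sigma)$ and $N(\Omega|_{\Gamma^\sigma_{n,a}})$ are nonnegative and lower semicontinuous in $(\sigma,a)$. Indeed, each is an increasing limit of continuous functions, obtained by inserting compactly supported cutoffs on $X$. A bound on their normalized sums over $\Sigma_q$ that is uniform in large $q$ therefore bounds their integrals for $\mathfrak m_\Lambda\otimes da$.

\emph{Step 2: condition \textup{(B)}.} At a point $y$ of the curve, choose $j$ with $x_j(y)\neq0$. The multiplicity of $E$ at $y$ is the sum of the orders of the poles of the functions $x_j/x_i$ and $x_j/(x_i-x_{i'})$, $i<i'$.

Suppose that $y$ is a ramification point of index $d$. The curve is smooth and embedded in the product of $\bP^N$ and the base curve, so some $d(x_i/x_j)$ is nonzero at $y$. Since $dt$ vanishes to order at least $d-1$, the function $d(x_i/x_j)/dt$ has a pole of order at least $d-1$.

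Thus $R^\sigma_{n,a}$ is dominated by the sum of the polar divisors of a fixed finite list of functions. By Proposition \ref{prop:heights}, these functions satisfy the hypothesis of Lemma \ref{lmm:liouville} with $H=O_\Lambda(n)$. Step 1 gives
\[
\int_{S(\bC)}G_n\,d\mathfrak m_\Lambda\leq C_\Lambda\,n,\qquad\text{where }G_n(\sigma)=D_n^{-1}\,\bE\,N(R^\sigma_{n,a}).
\]
If $F$ is a number field, this is (B) with $\kappa=1$ for every embedding. In general, $\sum_nn^{-3}G_n$ is integrable for every $\mathfrak m_\Lambda$, hence finite almost everywhere. This is (B) with $\kappa=3$.

\emph{Step 3: condition \textup{(C)}.} Let $p:X\to\bP^r$ be a morphism over $F$, spread out over a dense open subset of $S$. We restrict $\cU_n$ accordingly, which changes neither the constants in Proposition \ref{prop:heights} nor the integrals. By (H1) and Proposition \ref{prop:heights}, Lemma \ref{lmm:liouville} applies to $p$ with a bound $H_p$ independent of $n$. Step 1 and Fatou's lemma give
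\begin{equation}\label{eq:area}
\int_{S(\bC)}I(p^*\omega)\,d\mathfrak m_\Lambda\leq C_\Lambda(H_p+c_r).
\end{equation}
The same holds for a finite positive combination of such forms, by adding the bounds before applying Fatou's lemma. So $I(x^*\omega)$ and $I(\Omega_{\fa})$ are finite almost everywhere.

Finally, for any integer $q\geq1$, we have $\Omega_{\fa_q}=p_q^*\omega+mq\,x^*\omega$, where $p_q=[s_i^q:t\,x_j^{mq}]$. The target dimension of $p_q$ does not depend on $q$, and
\[
h(p_q(y))\leq q\,h\big([s_i:x_j^m](y)\big)+h(t(y)).
\]
Hence $H_{p_q}=O_\Lambda(q)$. By \eqref{eq:area}, the integrals of $q^{-1}I(\Omega_{\fa_q})$ are bounded in $q$. Fatou's lemma shows that $\liminf_qq^{-1}I(\Omega_{\fa_q})$ is finite almost everywhere.

There are only countably many vertical ideals over $F$. So (B) and (C) hold simultaneously for almost every embedding, and for every embedding when $F$ is a number field. Every closed $V\subset\cX_0$ is the zero set of a vertical ideal. Proposition \ref{prop:criterion} now gives all the assertions. \qed

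\end{document}
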